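\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}\def\W{\mathbb W}
\def\PP{\mathscr P}\def\L{\mathscr L}\def\F{\mathscr F}\def\S{\mathscr S}
\def\EE{\mathscr E}\def\A{\mathscr A}\def\K{\mathscr K}
\def\LL{\mathfrak L}\def\g{\mathfrak g}
\def\d{\mathrm d}\def\e{\mathrm e}\def\Lip{\mathrm{Lip}}
\def\Div{\operatorname{div}}\def\ad{\operatorname{ad}}
\def\vv{\varepsilon}\def\nn{\nabla}\def\pp{\partial}\def\si{\sigma}
\def\<{\langle}\def\>{\rangle}

\title{\bf Asymptotic Bismut Formula on the Wasserstein Space and Ergodicity of McKean--Vlasov SDEs with Common Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
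\begin{document}
\maketitle

\begin{abstract}
A McKean--Vlasov SDE with additive common noise generates a Markov semigroup on the Wasserstein space. Although the noise is finite-dimensional, we prove an asymptotic Bismut formula for the Lions derivative of this semigroup under a H\"ormander condition. The weight is bounded in $L^2$ uniformly in time, and the remainder decays at any prescribed exponential rate. As a consequence, for the double-well potential on $\R^d$, $d\ge2$, an arbitrarily small common noise removes every phase transition: the invariant measure is unique, the semigroup contracts exponentially, and the particle system converges in law uniformly in time. The interaction kernel is smooth and Lipschitz, but it need not be small, attractive or a gradient, and the temperature is arbitrary. For $d=1$ the same holds for confining polynomial potentials of degree at least six, and for quartic ones with a class of entire kernels which includes the Curie--Weiss interaction.
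\end{abstract}

\section{Introduction}

A Bismut formula expresses the derivative of a semigroup without differentiating the test function. For McKean--Vlasov SDEs, Ren and Wang \cite{RW} proved such a formula for the Lions derivative in the initial distribution. Bao, Ren and Wang \cite{BRW} extended it to equations with memory. Where an exact formula fails they obtained, following \cite{KS}, an asymptotic one, in which the derivative of the test function survives in an exponentially small term. A class of distribution dependent noises is treated in \cite{HW}. All these results concern observables $\int f\,\d\mu_t$ which are linear in the law $\mu_t$ of the solution. The flow $\mu_0\mapsto\mu_t$ is deterministic, so it does not regularize general functions of $\mu_t$. It may also have several equilibria, as happens for a double-well potential with quadratic interaction at low temperature \cite{Daw}.

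When all particles also feel a common Brownian motion, $\mu_t$ becomes a diffusion on the Wasserstein space. One then asks whether its semigroup has a Bismut formula, and whether the noise restores uniqueness of the equilibrium. Smoothing or uniqueness results are known for some infinite-dimensional noises \cite{ABKO,DH} and for sufficiently strong mixing transport noise \cite{GGM}. The standard additive common noise is much more degenerate, since it only translates the measure. For this noise and non-convex confinement, uniqueness has been proved without idiosyncratic noise by Maillet \cite{M}, and for weak interactions in dimension one by Bao and J. Wang \cite{BW}. Closest to our work, Delarue, Tanr\'e and Maillet \cite{DTM} proved it when the interaction attracts particles to their conditional mean and the idiosyncratic noise is small. To our knowledge, no result covers general interactions at general temperatures.

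Our purpose is to answer both questions without such restrictions, when the confinement is anharmonic.

\

Let $\PP_1$ be the space of probability measures on $\R^d$ with finite first moment, equipped with the Wasserstein distance $\W_1$. For $F:\PP_1\to\R$, let $\Lip(F)$ be its Lipschitz constant. Given $\si,\si_0>0$, consider
\begin{equation}\label{E}
\d X_t=\{b(X_t)+(K*\mu_t)(X_t)\}\d t+\si\,\d B_t+\si_0\,\d W_t,\qquad \mu_t=\L(X_t\,|\,W).
\end{equation}
Here $B$ and $W$ are $d$-dimensional Brownian motions, and $X_0,B,W$ are independent. We make the following assumption.

\paragraph{(A)} $b,K\in C^\infty(\R^d;\R^d)$, and each of their derivatives grows at most polynomially. Moreover:
\begin{enumerate}
\item[$(A_1)$] $\nn K$ is bounded.
\item[$(A_2)$] There are $L,\theta,\gamma>0$ such that $v\cdot\nn_vb(x)\le(L-\theta|x|^\gamma)|v|^2$ for $x,v\in\R^d$.
\end{enumerate}

By Section 2, $(\mu_t)$ is a Markov process on $\PP_1$. Its semigroup is
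$$P_tF(\mu):=\E F(\mu_t),\qquad \mu_0=\mu .$$
The model case is $b(x)=x-|x|^2x$ with $d\ge2$. In this case, for every $K$ as in {\bf (A)} and all $\si,\si_0,\delta>0$, we prove
$$D^L_\phi P_TF(\mu)=\E[F(\mu_T)M_T]+O\big(\e^{-\delta T}\|D^LF\|_\infty\big),\qquad \sup_T\E M_T^2<\infty .$$
We deduce that $P_t$ has exactly one invariant probability measure $\Pi$, and that for some $C,\lambda>0$,
$$\Lip(P_tF)\le C\e^{-\lambda t}\Lip(F),\qquad t\ge0.$$
Furthermore, the law of the empirical measure of $N$ particles approaches $\Pi$, up to the sampling error, in a time independent of $N$. The constants come from a compactness argument and are not explicit.

The mechanism is as follows. Diffusion and interaction commute with translations, so the bracket of the noise with the drift is the transport along $\pp_ib$, whatever $K$ is. For an anharmonic confinement as above, the derivatives of $b$ generate the Lie algebra of all polynomial vector fields, and these move a positive density in a dense set of directions.

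The route from brackets to a gradient estimate and then to a spectral gap is due to Hairer and Mattingly \cite{HM06,HM08,HM11}. Their theory concerns SPDEs with additive forcing, whereas $\mu_t$ solves an SPDE with transport noise. The use of compactness and of a qualitative dense-range property follows the approach of Kuksin, Nersesyan and Shirikyan \cite{KNS} to bounded noises. Large Lie algebras of vector fields have been used to control ensembles of points, see for instance \cite{AS}.

\

Section 2 solves \eqref{E} for a fixed path of $W$, and Section 3 computes the derivatives of the solution. In Section 4 we formulate the H\"ormander condition, show that it gives the Malliavin derivative a dense range, and verify it in examples. The Bismut formula is proved in Section 5. Ergodicity and the particle approximation are treated in Section 6.

\section{Well-posedness and regularity}

Let $\tau_x$ denote the translation of measures by $x$. Fix a continuous path $w$ in $\R^d$ with $w_0=0$. If $\si_0W$ is replaced by $w$ in \eqref{E}, then $Y=X-w$ solves
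\begin{equation}\label{Y}
\d Y_t=\beta_t(Y_t)\d t+\si\,\d B_t,\qquad \beta_t:=b(\cdot+w_t)+K*\nu_t,\quad \nu_t:=\L(Y_t),\quad\nu_0=\mu .
\end{equation}
We put $S_t(\mu,w):=\tau_{w_t}\nu_t$. As long as $w$ is fixed, $\E$ integrates only over $B$ and the initial $\si$-field $\F_0$. Let $\S$ be the Schwartz space. We identify an absolutely continuous measure with its density. Constants $c,C>0$ may change from line to line.

Integrating $(A_2)$ along a segment gives $\theta_1>0$ such that
\begin{equation}\label{dis}
(b(x)-b(y))\cdot(x-y)\le\big\{L-\theta_1|y|^\gamma-\theta_1|x-y|^\gamma\big\}|x-y|^2 .
\end{equation}
Let $\Phi_{s,t}$ solve $\pp_t\Phi_{s,t}=\nn\beta_t(Y_t)\Phi_{s,t}$ with $\Phi_{s,s}=I$. By {\bf (A)},
\begin{equation}\label{Phi}
\|\Phi_{s,t}\|\le\e^{(L+\|\nn K\|_\infty)(t-s)} .
\end{equation}

\begin{lem}\label{L1}
Assume {\bf (A)}. Then \eqref{Y} is well-posed for $\mu\in\PP_1$, and the following hold.
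\begin{enumerate}
\item[$(1)$] $S_t(\mu,w)$ is continuous in $(t,\mu,w)$, and $\W_1(S_t(\mu,w),S_t(\mu',w))\le\e^{ct}\W_1(\mu,\mu')$ with $c$ independent of $w$.
\item[$(2)$] For $0<t_0<T$ and $a,R>0$ there is $C$ such that $\E(\e^{a|Y_t|^2}|\F_0)\le C$ whenever $t\in[t_0,T]$, $\mu\in\PP_1$ and $\sup_{[0,T]}|w|\le R$.
\item[$(3)$] For $t>0$, $\nu_t$ belongs to $\S$ and is positive a.e. As an element of $\S$, it is continuous in $(t,\mu,w)$ and $C^1$ in $t$, with $\pp_t\nu_t=\frac{\si^2}2\Delta\nu_t-\Div(\nu_t\beta_t)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For a prescribed flow $\nu\in C([0,T];\PP_1)$, the drift is locally Lipschitz and one-sided Lipschitz, so the SDE is well-posed. Two solutions driven by the same $B$, with data $(\nu,w)$ and $(\nu',w')$, satisfy
\begin{equation}\label{diff}
\frac{\d}{\d t}|Y_t-Y_t'|\le C|Y_t-Y'_t|+C\,\W_1(\nu_t,\nu_t')+|b(Y_t+w_t)-b(Y_t+w'_t)| .
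\end{equation}
With $w=w'$, Picard iteration in $\nu$ gives well-posedness, and Gronwall's lemma gives the Lipschitz bound. If $\mu$ has compact support, then $\sup_{t\le T}|Y_t|$ has all moments, and \eqref{diff} gives continuity in $w$. The Lipschitz bound extends this to all $\mu$.

(2) For compactly supported $\mu$, It\^o's formula and \eqref{dis} show that $m(t)=\E|Y_t|^2$ satisfies $m'\le C-cm^{1+\gamma/2}$. Hence $m\le C$ on $[t_0/2,T]$, whatever $m(0)$ is. By (1), this bound holds for every $\mu$. On this interval we thus have $y\cdot\beta_t(y)\le C-c|y|^{2+\gamma}$, and $V(y)=\e^{a|y|^2}$ satisfies
$$\tfrac{\si^2}2\Delta V+\beta_t\cdot\nn V\le C-cV(\log V)^{1+\gamma/2}.$$
The function $r(\log r)^{1+\gamma/2}$ is convex on $[1,\infty)$, and its reciprocal is integrable at infinity. So Jensen's inequality and ODE comparison bound $\E(V(Y_t)|Y_{t_0/2}=y)$ uniformly in $y$ and $t\in[t_0,T]$.

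(3) We apply Malliavin calculus to the increments of $B$ after time $t_0$, for $t\in[2t_0,T]$. By (2), all moments of $\sup_{[t_0,T]}|Y|$ are bounded, and the derivatives of $\beta_s$ grow polynomially, uniformly in $s\in[t_0,T]$. The first Malliavin derivative of $Y_t$ is $\si\Phi_{s,t}$. The higher ones solve linear ODEs with propagator $\Phi$, whose forcing terms are polynomials in lower derivatives and in the $\nn^k\beta_s(Y_s)$. By \eqref{Phi}, they all have bounded moments of every order.

Put $\Lambda=1+\sup_{s\in[t_0,T]}\|\nn\beta_s(Y_s)\|$. Then $\|\Phi_{s,t}-I\|\le C\Lambda(t-s)$, so the Malliavin matrix is at least $c\Lambda^{-1}I$. By \cite[Proposition 2.1.5]{N} and the bounds in its proof, $\nu_t$ lies in a bounded subset of $\S$ depending only on $t_0,T,R$. Such subsets are relatively compact, so the continuity in (1) also holds in $\S$. The Fokker--Planck equation then gives the $C^1$ property. Finally, the drift is locally bounded and there is no explosion, so $\nu_t$ is equivalent to Lebesgue measure by Girsanov's theorem.
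\end{proof}

Conditioning on $W$ shows that \eqref{E} is well-posed, with $\mu_t=S_t(\mu,\si_0W)$. The Markov property follows from
\begin{equation}\label{coc}
S_{s+t}(\mu,w)=S_t\big(S_s(\mu,w),\,w_{s+\cdot}-w_s\big).
\end{equation}
As in the proof of (2), It\^o's formula for \eqref{E} gives $m'\le C-cm^{1+\gamma/4}$ for $m(t)=\E\mu_t(|\cdot|^4)$. Therefore
\begin{equation}\label{mom}
\sup_{t\ge0}\E\mu_t(|\cdot|^4)\le C+\mu_0(|\cdot|^4),\qquad \sup_{\mu_0\in\PP_1}\,\sup_{t\ge1}\E\mu_t(|\cdot|^4)\le C .
\end{equation}

\section{The intrinsic and Malliavin derivatives of $\mu_t$}

Consider the signed measures $\eta$ of total mass zero with finite first moment, and write $\<f,\eta\>=\int f\d\eta$. Let $\EE$ be their completion under
$$\|\eta\|_*:=\sup\{\<f,\eta\>:\ \Lip(f)\le1\}.$$
The dual of $\EE$ is the space of Lipschitz functions modulo constants, see \cite{Wv}. By truncation and mollification, the supremum may be restricted to $f\in C_c^\infty$. The measures $\delta_x-\delta_y$ span a dense subspace of $\EE$, translations are isometries, and $\S_0:=\{\eta\in\S:\int\eta=0\}$ embeds continuously. Moreover,
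\begin{equation}\label{quo}
\|\eta\|_*=\inf\big\{\|m\|_{L^1}:\ m\in L^1(\R^d;\R^d),\ \eta=-\Div m\big\},\qquad\eta\in\EE,
\end{equation}
because the adjoint of $-\Div:L^1\to\EE$ is the isometry $f\mapsto\nn f$.

\begin{defn}
For $F:\PP_1\to\R$, $\mu\in\PP_1$ and $\phi\in L^1(\mu;\R^d)$, the intrinsic derivative along $\phi$ is, as in \cite{BRW},
$$D^L_\phi F(\mu):=\lim_{\vv\to0}\vv^{-1}\big\{F(\mu\circ({\rm Id}+\vv\phi)^{-1})-F(\mu)\big\}.$$
It coincides with the Lions derivative whenever the latter exists. We write $F\in C_b^1(\PP_1)$ if $F$ is bounded and there are functions $F'(\mu)\in C^1(\R^d)$ such that $D^LF(\mu)(x):=\nn F'(\mu)(x)$ is bounded and jointly continuous, and
$$F(\mu')-F(\mu)=\int_0^1\<F'((1-a)\mu+a\mu'),\mu'-\mu\>\,\d a,\qquad\mu,\mu'\in\PP_1 .$$
\end{defn}

For a vector field $u$, put $T_u\rho:=-\Div(\rho u)$. Fix $(\mu,w)$, and let $Q_{s,t}$ be the transition operators of the diffusion with drift $\beta$ and noise $\si B$. By \eqref{Phi}, $\Lip(Q_{s,t}f)\le\e^{c(t-s)}\Lip(f)$, so their action $Q^*_{s,t}$ on measures extends to $\EE$. For $t>0$ and $\eta\in\EE$, let
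$$R_t\eta:=T_{K*\eta}\nu_t,\qquad (K*\eta)(x):=\<K(x-\cdot),\eta\>.$$
Then $\|R_t\eta\|_*\le\|K*\eta\|_\infty\le\|\nn K\|_\infty\|\eta\|_*$. We define the linearized flow $J_{s,t}=J^{\mu,w}_{s,t}$ on $\EE$ by the Volterra equation
\begin{equation}\label{J}
J_{s,t}\eta=Q^*_{s,t}\eta+\int_s^tQ^*_{r,t}R_rJ_{s,r}\eta\,\d r,\qquad 0\le s\le t .
\end{equation}

\begin{lem}\label{L2}
Assume {\bf (A)}. Then $\|J_{s,t}\|\le\e^{c(t-s)}$ with $c$ independent of $(\mu,w)$, and $J_{s,t}^{\mu,w}\eta$ is continuous in $(s,t,\mu,w,\eta)$. For $\eta\in\S_0$ and $0<s<t$,
\begin{equation}\label{back}
\pp_sJ_{s,t}\eta=-J_{s,t}\big\{\tfrac{\si^2}2\Delta\eta+T_{\beta_s}\eta+R_s\eta\big\}.
\end{equation}
\end{lem}

\begin{proof}
Iterating \eqref{J} gives a uniformly convergent series and the norm bound. By \eqref{diff} and Lemma \ref{L1}(1), $Q^*_{s,t}(\delta_x-\delta_y)$ is continuous in $(s,t,\mu,w)$. Hence so is $Q^*_{s,t}\eta$ for each $\eta\in\EE$. By Lemma \ref{L1}(3), $R_t$ is norm continuous in $(t,\mu,w)$ for $t>0$. The continuity of $J$ follows by dominated convergence.

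For $f\in C_c^\infty$ and $s>0$, the function $Q_{s,t}f$ is smooth in space with derivatives of polynomial growth, and it solves the backward Kolmogorov equation. Integrating this equation against $\eta\in\S_0$ gives
$$Q^*_{s,t}\eta=\eta+\int_s^tQ^*_{r,t}\big\{\tfrac{\si^2}2\Delta\eta+T_{\beta_r}\eta\big\}\d r\quad\text{in }\EE .$$
The series for $J$ also satisfies $J_{s,t}\eta=Q^*_{s,t}\eta+\int_s^tJ_{r,t}R_rQ^*_{s,r}\eta\,\d r$. Differentiating this identity in $s$ yields \eqref{back}.
\end{proof}

We now perturb the initial value and the path together. Let $v_0$ be an integrable $\F_0$-measurable vector, and let $u:[0,\infty)\to\R^d$ be continuous. Let $Y^\vv$ solve \eqref{Y} with initial value $Y_0+\vv v_0$ and with the extra drift $\vv u_t$. Then
$$\mu_t^\vv:=\tau_{w_t}\L(Y_t^\vv)=S_t\Big(\L(Y_0+\vv v_0),\ w+\vv\int_0^\cdot u_s\d s\Big).$$

\begin{lem}\label{L3}
Assume {\bf (A)}. The derivative $v_t=\pp_\vv Y^\vv_t|_{\vv=0}$ exists in $L^1$ and is linear in $(v_0,u)$. With $C$ independent of $(\mu,w)$,
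\begin{equation}\label{vb}
|v_t|+\frac{|Y_t^\vv-Y_t|}{|\vv|}\le C\e^{Ct}\Big(|v_0|+\E|v_0|+\int_0^t|u_s|\d s\Big).
\end{equation}
Define $\<f,\eta_t\>:=\E[\nn f(Y_t)\cdot v_t]$ for Lipschitz $f\in C^1(\R^d)$. Then
\begin{equation}\label{chain}
\pp_\vv F(\mu_t^\vv)|_{\vv=0}=\<F'(\mu_t^0),\tau_{w_t}\eta_t\>,\qquad F\in C_b^1(\PP_1).
\end{equation}
If $\eta_0\in\EE$, then $\eta_t\in\EE$ and
\begin{equation}\label{var}
\eta_t=J_{0,t}\eta_0+\int_0^tJ_{s,t}T_{u_s}\nu_s\,\d s .
\end{equation}
\end{lem}

\begin{proof}
Let $v$ be the solution, obtained by Picard iteration, of the linear equation
\begin{equation}\label{v}
\dot v_t=\nn\beta_t(Y_t)v_t+(K*\eta_t)(Y_t)+u_t .
\end{equation}
Note that $\|K*\eta_t\|_\infty\le C\E|v_t|$. The argument for \eqref{diff} gives \eqref{vb}. The error $r^\vv_t=\vv^{-1}(Y^\vv_t-Y_t)-v_t$ satisfies, on bounded time intervals,
$$|r_t^\vv|\le C\int_0^t\E|r^\vv_s|\d s+\kappa_\vv,$$
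where $\kappa_\vv\to0$ a.s. by the continuity of $\nn b$ and $\nn K$. By \eqref{vb} we may take $\kappa_\vv$ dominated by an integrable variable. Gronwall's lemma gives $\E|r^\vv_t|\to0$, and \eqref{chain} follows from the definition of $C_b^1(\PP_1)$.

Next, solve \eqref{v} by variation of constants. By the Markov property, the conditional expectation of $\Phi_{s,t}^*\nn f(Y_t)$ given the past at time $s$ is $\nn Q_{s,t}f(Y_s)$. Hence
$$\<f,\eta_t\>=\<Q_{0,t}f,\eta_0\>+\int_0^t\<Q_{s,t}f,\,T_{K*\eta_s+u_s}\nu_s\>\,\d s .$$
If $\eta_0\in\EE$, this is a Volterra equation in $\EE$. By \eqref{J}, its unique solution is \eqref{var}.
\end{proof}

Thus, up to a translation and the factor $\si_0$, the Malliavin derivative of $\mu_1$ with respect to $W$ is the operator
$$\A^{\mu,w}u:=\int_0^1J_{t,1}T_{u_t}\nu_t\,\d t,\qquad u\in C_c((0,1);\R^d).$$
It satisfies $\|\A^{\mu,w}u\|_*\le C\int_0^1|u_t|\d t$, and $\A^{\mu,w}u$ is continuous in $(\mu,w)$.

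The next lemma uses the Bismut formula of \cite{RW,BRW}, applied to the idiosyncratic noise, to obtain compactness.

\begin{lem}\label{L4}
Assume {\bf (A)}. For each $R>0$ there is a compact set $\K_R\subset\PP_1\times\EE$ such that
$(S_1(\mu,w),\tau_{w_1}\eta_1)\in\K_R$
whenever $\mu\in\PP_1$, $\sup_{[0,1]}|w|\le R$, $\E|v_0|\le2$ and $u=0$.
\end{lem}

\begin{proof}
Let $k_t=\si^{-1}\{v_t+t(K*\eta_t)(Y_t)\}$. This process is adapted, and $|k_t|\le C(1+|v_0|)$. By \eqref{v}, $z_t=tv_t$ solves $\dot z_t=\nn\beta_t(Y_t)z_t+\si k_t$ with $z_0=0$. So $v_1$ is the Malliavin derivative of $Y_1$ with respect to $B$ in the direction $\int_0^\cdot k_t\d t$. Integration by parts, conditionally on $\F_0$, gives
$$\<f,\eta_1\>=\E\Big[f(Y_1)\int_0^1k_t\cdot\d B_t\Big].$$
Thus $\eta_1$ is a signed measure. By the conditional Cauchy--Schwarz inequality and Lemma \ref{L1}(2), the pair in the statement belongs to
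$$\Big\{(\mu',\eta):\ \int|x|^2\d\mu'+\int(1+|x|^2)\,\d|\eta|\le C(R)\Big\}.$$
This set is compact in $\PP_1\times\EE$ by the theorems of Prokhorov and Arzel\`a--Ascoli.
\end{proof}

\section{H\"ormander's condition on the Wasserstein space}

\subsection{A general result}

By a \emph{field} we mean a continuous polynomial map $A:\S\to\S_0$. Fields form a Lie algebra under
$$[A,A'](\rho):=DA'(\rho)A(\rho)-DA(\rho)A'(\rho).$$
For smooth vector fields $u,v$ with derivatives of polynomial growth, we have $[T_u,T_v]=T_{[u,v]}$, where $[u,v]=\nn_uv-\nn_vu$. Formally, $\d\mu_t=A_0(\mu_t)\d t+\si_0\sum_iA_i(\mu_t)\circ\d W^i_t$ with
$$A_0(\rho):=\tfrac{\si^2}2\Delta\rho+T_b\rho+T_{K*\rho}\rho,\qquad A_i(\rho):=-\pp_i\rho,\quad1\le i\le d .$$
Let $\LL$ be the smallest linear space of fields which contains $A_1,\dots,A_d$ and is stable under $[A_j,\cdot]$ for $0\le j\le d$.

\paragraph{(H)} Let $\rho\in\S$ be an a.e. positive probability density with $\int\e^{a|x|^2}\rho(x)\d x<\infty$ for all $a>0$. Then every Lipschitz function $f$ with $\<f,A(\rho)\>=0$ for all $A\in\LL$ is constant.

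\begin{thm}\label{T1}
Assume {\bf (A)} and {\bf (H)}. Almost surely, $\A^{\mu,\si_0W}$ has dense range in $\EE$ for every $\mu\in\PP_1$.
\end{thm}

\begin{proof}
Almost surely, $w=\si_0W$ is $\frac25$-H\"older on $[0,1]$ and
\begin{equation}\label{rough}
\limsup_{r\downarrow0}r^{-1/2}|e\cdot(w_{t+r}-w_t)|>0\quad\text{for all }e\in\R^d\setminus\{0\}\text{ and rational }t\in(0,1).
\end{equation}
Indeed, by Blumenthal's zero--one law, $r^{-1/2}(W_{t+r}-W_t)$ visits each rational ball for arbitrarily small $r$. This is a form of the true roughness of \cite{FS}. Fix such a path $w$ and $\mu\in\PP_1$, and let $f\in\EE^*$ vanish on the range of $\A^{\mu,w}$. We must show that $f=0$.

For a field $A$ and $x\in\R^d$, put $A^x:=\tau_{-x}\circ A\circ\tau_x$ and
$$G_A(t,x):=\<f,J_{t,1}A^x(\nu_t)\>,\qquad t\in(0,1).$$
Since $A_i$ generates the translations in the $i$th direction,
\begin{equation}\label{Gx}
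\pp_{x_i}G_A=G_{[A_i,A]} .
\end{equation}
Lemma \ref{L1}(3) says that $\pp_t\nu_t=A_0^{w_t}(\nu_t)$, and \eqref{back} says that $\pp_tJ_{t,1}\eta=-J_{t,1}DA_0^{w_t}(\nu_t)\eta$. So $\pp_tG_A$ exists, is jointly continuous, and satisfies
\begin{equation}\label{Gt}
(\pp_tG_A)(t,w_t)=G_{[A_0,A]}(t,w_t).
\end{equation}

Let $\mathfrak G$ be the linear space of fields $A$ such that $G_A(t,w_t)=0$ for all $t\in(0,1)$. It contains $A_1,\dots,A_d$, because for every $u$,
$$0=\<f,\A^{\mu,w}u\>=\sum_i\int_0^1u^i_t\,G_{A_i}(t,w_t)\,\d t .$$
Let $A\in\mathfrak G$. By Taylor's formula,
$$0=G_A(t+r,w_{t+r})=\nn_xG_A(t,w_t)\cdot(w_{t+r}-w_t)+O(r^{4/5}).$$
By \eqref{rough}, $\nn_xG_A(t,w_t)=0$ for rational $t$, and then for all $t$ by continuity. In view of \eqref{Gx}, $[A_i,A]\in\mathfrak G$ for $1\le i\le d$. Repeating this step shows that $\nn_x^2G_A(t,w_t)=0$ as well. Expanding to third order in $x$, we now get
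$$0=G_A(t+r,w_{t+r})=r\,(\pp_tG_A)(t,w_t)+o(r)+O(r^{6/5}).$$
By \eqref{Gt}, $[A_0,A]\in\mathfrak G$. We have proved that $\LL\subset\mathfrak G$.

Fix $t\in(0,1)$. By Lemma \ref{L1}, $\rho=\tau_{w_t}\nu_t$ is a density of the kind considered in {\bf (H)}. The inclusion $\LL\subset\mathfrak G$ means that the Lipschitz function $(J_{t,1}^*f)(\cdot-w_t)$ annihilates $A(\rho)$ for all $A\in\LL$. So it is constant, that is, $\<f,J_{t,1}\eta\>=0$ for all $\eta\in\EE$. Letting $t\uparrow1$ gives $f=0$.
\end{proof}

\subsection{Anharmonic confinement}

\begin{thm}\label{T2}
Assume {\bf (A)}. Then {\bf (H)} holds in each of the following cases.
\begin{enumerate}
\item[$(1)$] $b(x)=-c|x|^{2k-2}x+p(x)$, where $c>0$ and $p$ is a polynomial vector field of degree at most $2k-2$. Here $k$ is an integer, with $k\ge2$ if $d\ge2$ and $k\ge3$ if $d=1$.
\item[$(2)$] $d=1$, $b$ is a cubic polynomial, and $K$ extends to an entire function with $|K(z)|\le C\e^{C|z|^2}$ on $\mathbb C$.
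\item[$(3)$] $b=p+\nn U$, where $p$ is a polynomial vector field, $\hat U\ne0$ a.e., and $\int\e^{a|\xi|}|\hat U(\xi)|\d\xi<\infty$ for some $a>0$.
\end{enumerate}
\end{thm}

In case (1), $(A_2)$ holds automatically with $\gamma=2k-2$. Cases (1) and (3) put no further condition on $K$. Case (2) covers $b(x)=x-x^3$ with linear, Gaussian or trigonometric kernels. In case (3), $U$ may be an arbitrarily small Gaussian bump.

Let $\g$ be the Lie algebra of vector fields on $\R^d$ generated by the derivatives $\pp^\alpha b$, $|\alpha|\ge1$. Case (1) rests on an algebraic fact.

\begin{lem}\label{L5}
In case $(1)$, $\g$ consists of all polynomial vector fields.
\end{lem}

\begin{proof}
The leading homogeneous parts of the elements of $\g$ span a Lie algebra, which contains all derivatives of positive order of $|x|^{2k-2}x$. If this algebra contains all polynomial fields, then so does $\g$, by induction on the degree. We may therefore take $b=\nn V$ with $V=|x|^{2k}$. Then $\g$ is invariant under permutations of the coordinates. We write vector fields as derivations, and use
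\begin{equation}\label{br}
[x_1^2\pp_1,x_1^n\pp_1]=(n-2)x_1^{n+1}\pp_1,\qquad [x_jx_1\pp_1,x^\alpha\pp_1]=(\alpha_1-1)x_jx^\alpha\pp_1\quad(j\ne1).
\end{equation}
If $d=1$ and $k\ge3$, then $x^n\pp\in\g$ for $n\le4$, and the first identity gives all $n$. Let now $d\ge2$.

For $1\le j\le k$, the derivatives of $V$ of order $2k-j$ span the homogeneous polynomials of degree $j$. Otherwise, some homogeneous $q\ne0$ of degree $j$ would satisfy $q(\pp)V=0$. But $V$ is a positive multiple of $\int_{S^{d-1}}(x\cdot e)^{2k}\d e$, so $\Delta^{k-j}q(\pp)^2V$ is a positive multiple of $\int_{S^{d-1}}q(e)^2\d e>0$.

Taking $j=1,2$, we see that $\g$ contains the constant fields and the symmetric linear fields. By brackets it contains all linear fields. It also contains
$$Z:=\nn(x_1|x|^2)=\Big(3x_1^2+\sum_{j\ge2}x_j^2\Big)\pp_1+2x_1\sum_{j\ge2}x_j\pp_j .$$
Indeed, $x_1|x|^2=\frac14\pp_1V$ if $k=2$, and we may take $j=3$ if $k\ge3$. Now
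$$[x_2\pp_1,[x_2\pp_1,Z]]=2x_2^2\pp_1,\qquad [x_j\pp_1,x_1^2\pp_j]=2x_1x_j\pp_j-x_1^2\pp_1\quad(j\ne1).$$
So $x_j^2\pp_1$ and $2x_1x_j\pp_j-x_1^2\pp_1$ belong to $\g$ for $j\ne1$. Subtracting all of them from $Z$ leaves $(d+2)x_1^2\pp_1$. Hence $x_ix_j\pp_j\in\g$ for all $i,j$.

The second identity in \eqref{br} now gives $x^\alpha\pp_1\in\g$ when $\alpha_1\in\{0,2\}$, and a bracket with $\pp_1$ gives the case $\alpha_1=1$. By symmetry, $x_1^3\pp_2$ and $x_1^2x_2\pp_2$ are in $\g$. Since
$$[x_2\pp_1,x_1^3\pp_2]=3x_1^2x_2\pp_2-x_1^3\pp_1,$$
we obtain $x_1^3\pp_1\in\g$. The two identities in \eqref{br} then give $x^\alpha\pp_1\in\g$ for $\alpha_1\ge3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The Laplacian and the interaction term commute with translations, so $[A_i,A_0]=T_{\pp_ib}$. Hence the fields $T_{\pp^\alpha b}$, $|\alpha|\ge1$, belong both to $\LL$ and to the Lie algebra generated by $A_0,\dots,A_d$. By the Jacobi identity, $\LL$ is stable under brackets with every element of this algebra. Consequently,
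\begin{equation}\label{gL}
T_u\in\LL\quad\text{and}\quad[T_u,\LL]\subset\LL,\qquad u\in\g .
\end{equation}
Let $\rho$ and $f$ be as in {\bf (H)}. Then $\int(u\cdot\nn f)\rho=0$ for all $u\in\g$.

(1) By Lemma \ref{L5}, all moments of $\rho\nn f$ vanish. The Fourier transform of $\rho\nn f$ is entire, so $\rho\nn f=0$ and $f$ is constant.

(2) Here $\g$ is spanned by $1,x,x^2$, so $\int x^nf'\rho=0$ for $n\le2$. We obtain the other moments by scaling. The flow of $T_x$ pushes measures forward under $x\mapsto\e^rx$. Conjugating $A_0$ by this flow gives the fields
$$A^{(r)}(\rho)=\tfrac{\si^2}2\e^{-2r}\rho''+T_{b_r}\rho+T_{K_r*\rho}\rho,\qquad b_r:=\e^{-r}b(\e^r\cdot),\quad K_r:=\e^{-r}K(\e^r\cdot).$$
For $j\ge1$ we have $\pp_r^jA^{(r)}|_{r=0}=(\ad T_x)^jA_0$. This field is in $\LL$, by \eqref{gL} and $[A_0,T_x]\in\LL$. Fix $n\ge0$ and set
$$\psi(r):=\big\<f,\{(\ad T_{x^2})^nA^{(r)}\}(\rho)\big\>.$$
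By \eqref{gL}, all derivatives of $\psi$ of positive order vanish at $0$.

By interpolation on unit intervals, every derivative of $\rho$ decays faster than any Gaussian. In each convolution we let the derivatives fall on the factor other than $K_r$. Then the interaction contributes to $\psi$ a finite sum of integrals
$$\iint K_r(x-y)g_1(x)g_2(y)\,\d x\,\d y,$$
where $g_1,g_2$ do not depend on $r$ and decay faster than any Gaussian. These integrals are entire in $r$, by the assumption on $K$. They are bounded for $r\ge0$, because then $|K_r(z)|\le C(1+|z|)$ for real $z$. The other terms of $\psi$ are exponentials in $r$. So $\psi$ is entire, and hence constant. If $c_3\ne0$ is the leading coefficient of $b$, then \eqref{br} gives
$$\psi(r)=c_3\,n!\,\e^{2r}\int x^{n+3}f'(x)\rho(x)\d x+O(\e^r),\qquad r\to\infty .$$
Thus all moments of $\rho f'$ vanish, and we conclude as in (1).

(3) The function $z\mapsto\int\nn U(x+z)\cdot\nn f(x)\rho(x)\d x$ is real analytic and tends to zero at infinity. Its derivatives of order greater than $\deg p$ vanish at $0$. So it is a polynomial, and hence zero. Taking Fourier transforms gives $\Div(\rho\nn f)=0$. Testing this equation against $f$ yields $\int|\nn f|^2\rho=0$.
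\end{proof}

\section{Asymptotic Bismut formula on the Wasserstein space}

\begin{thm}\label{T3}
Assume {\bf (A)} and {\bf (H)}. For every $\delta>0$ there is $C>0$ such that the following hold for all $T\ge2$.
\begin{enumerate}
\item[$(1)$] For $\mu\in\PP_1$ and $\phi\in L^1(\mu;\R^d)$, there are functionals $M_T\in\R$ and $\zeta_T\in\EE$ of $W|_{[0,T]}$ such that
\begin{equation}\label{Bis}
D^L_\phi P_TF(\mu)=\E[F(\mu_T)M_T]+\E\<F'(\mu_T),\zeta_T\>,\qquad F\in C_b^1(\PP_1),
\end{equation}
and
\begin{equation}\label{bd}
\E M_T=0,\qquad \E M_T^2+\e^{2\delta T}\,\E\|\zeta_T\|_*^2\le C\|\phi\|^2_{L^1(\mu)} .
\end{equation}
\item[$(2)$] For every bounded Lipschitz function $F$ on $\PP_1$,
\begin{equation}\label{LY}
\Lip(P_TF)\le C\|F\|_\infty+C\e^{-\delta T}\Lip(F).
\end{equation}
\end{enumerate}
\end{thm}

We build $M_T$ from finitely many controls of a simple form. A \emph{simple control} is a finite sum $u=\sum_kG_ku_k$, where $u_k\in C_c((0,1);\R^d)$ is deterministic and $G_k$ is a $C_b^\infty$ function of finitely many values of $W|_{[0,1]}$. Let $\pp_kG_k$ be the derivative of $G_k$ along $\int_0^\cdot u_k(t)\d t$, and put
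$$D^*(u):=\frac1{\si_0}\sum_k\Big(G_k\int_0^1u_k(t)\cdot\d W_t-\pp_kG_k\Big).$$
This variable is centered and square integrable.

\begin{lem}\label{L6}
Assume {\bf (A)} and {\bf (H)}. For any compact $\K\subset\PP_1\times\EE$ and $\vv>0$, there are simple controls $u^1,\dots,u^m$ such that
$$\min_{j\le m}\E\big\|J_{0,1}^{\mu,\si_0W}\eta-\A^{\mu,\si_0W}u^j\big\|_*^2<\vv^2,\qquad(\mu,\eta)\in\K .$$
\end{lem}

\begin{proof}
Fix $(\mu,\eta)$ and a sequence $(u_k)$ in $C_c((0,1);\R^d)$ which is dense for the $L^1$ norm. By Theorem \ref{T1}, there is a.s. a first index $\kappa$ with $\|J_{0,1}\eta-\A u_\kappa\|_*<\vv/2$. Recall that $J_{0,1}$ and $\A$ have deterministic bounds. So for large $n$, the control $\sum_{k\le n}1_{\{\kappa=k\}}u_k$ has mean square error less than $\vv^2$. Approximating the indicators in $L^2(\P)$, we find a simple control with the same property. For this fixed control, the error is continuous in $(\mu,\eta)$ by Lemma \ref{L2} and dominated convergence. Hence the control works on a neighbourhood of $(\mu,\eta)$, and finitely many such neighbourhoods cover $\K$.
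\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
(1) We treat, more generally, the derivative of $P_TF$ along $\L(Y_0+\vv v_0)$, where $\L(Y_0)=\mu$ and $v_0$ is any integrable $\F_0$-measurable vector. The theorem is the case $v_0=\phi(Y_0)$.

Let $w=\si_0W$ and $n_T=\lfloor T/2\rfloor$. We construct a random control $u$, supported in the intervals $(2n+1,2n+2)$, $0\le n<n_T$. For each fixed path of $W$, let $\eta_t$ be given by Lemma \ref{L3} for the pair $(v_0,-u)$. Put
$$\zeta_t:=\tau_{w_t}\eta_t,\qquad a_0:=\E|v_0|,\qquad a_n:=\|\zeta_{2n}\|_*\quad(n\ge1).$$
By Lemma \ref{L4}, $\zeta_1\in\EE$. By \eqref{coc}, we may restart at any integer time $n\ge1$ and use \eqref{var}, with data $(\mu_n,w_{n+\cdot}-w_n)$ and initial tangent vector $\zeta_n$. In particular, by \eqref{vb} and Lemma \ref{L2}, there is a constant $C_0$ such that $a_{n+1}\le C_0a_n$ whenever $u=0$ on $[2n,2n+2]$.

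Choose $R$ so large that the events $E_n:=\{\sup_{t\le1}|w_{2n+t}-w_{2n}|\le R\}$ satisfy $C_0^2\P(E_n^c)\le\frac12\e^{-4\delta}$. On $E_n\cap\{a_n>0\}$ we have
\begin{equation}\label{inK}
(\mu_{2n+1},\ \zeta_{2n+1}/a_n)\in\K_R .
\end{equation}
For $n=0$ this is Lemma \ref{L4}. For $n\ge1$, the density $\mu_{2n}$ is positive a.e. So by \eqref{quo}, $\zeta_{2n}/a_n=-\Div(\mu_{2n}\phi_n)$ for some $\phi_n$ with $\|\phi_n\|_{L^1(\mu_{2n})}\le2$. By \eqref{var}, the evolution of the tangent vector does not depend on how it is represented, and Lemma \ref{L4} applies again.

Take $u^1,\dots,u^m$ from Lemma \ref{L6}, for $\K=\K_R$ and $\vv^2=\frac12\e^{-4\delta}$. On $E_n\cap\{a_n>0\}$, let $j_n$ be the first index which works for the pair in \eqref{inK}; elsewhere let $j_n=1$. Write $W^n:=W_{2n+1+\cdot}-W_{2n+1}$, and define recursively
$$u_{2n+1+t}:=a_n1_{E_n}u^{j_n}_t(W^n),\qquad t\in[0,1].$$
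The variables $a_n,1_{E_n},j_n$ are bounded functions of $W|_{[0,2n+1]}$, and $W^n$ is independent of this part of the path. Hence
$$\E a_{n+1}^2\le\{\vv^2+C_0^2\P(E_n^c)\}\,\E a_n^2\le\e^{-4\delta}\,\E a_n^2 .$$
Since $\|\zeta_T\|_*\le Ca_{n_T}$, this gives the bound on $\zeta_T$ in \eqref{bd}. Next, set
$$M_T:=\sum_{n<n_T}a_n1_{E_n}D^*(u^{j_n})(W^n).$$
The terms are martingale differences, so $\E M_T=0$ and $\E M_T^2\le C\sum_n\e^{-4\delta n}a_0^2$.

It remains to prove \eqref{Bis}. Let $\Psi=F(\mu_T)$. For a deterministic control $g$, let $\pp_g\Psi$ be the derivative of $\Psi$ when $w$ is shifted along $\int_0^\cdot g_t\d t$. It is linear in $g$, and we denote by $\pp_u\Psi$ its value at $g=u(W)$. By \eqref{vb}, all difference quotients of $\Psi$ are bounded. So \eqref{chain} and linearity in $(v_0,u)$ give
$$\pp_\vv P_TF(\L(Y_0+\vv v_0))|_{\vv=0}=\E[\pp_u\Psi]+\E\<F'(\mu_T),\zeta_T\>.$$
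The control $u$ is a finite sum of terms $ZGg$. In each of them, $g$ is deterministic and supported in some $(2n+1,2n+2)$, $G$ is a smooth cylindrical function of $W^n$, and $Z$ is a bounded function of $W|_{[0,2n+1]}$. The shift along $g$ leaves $Z$ unchanged. Differentiating the Cameron--Martin formula, we obtain
$$\E[ZG\,\pp_g\Psi]=\E\Big[Z\Psi\Big(\frac G{\si_0}\int g_t\cdot\d W_t-\pp_gG\Big)\Big].$$
Summing over the terms gives $\E[\pp_u\Psi]=\E[\Psi M_T]$, which proves \eqref{Bis}.

(2) First let $F\in C_b^1(\PP_1)$, and let $(\xi,\xi')$ be an optimal coupling of $\mu$ and $\mu'$. The function $s\mapsto P_TF(\L(\xi+s(\xi'-\xi)))$ is Lipschitz by Lemma \ref{L1}(1). Applying (1) with $v_0=\xi'-\xi$ and integrating over $s\in[0,1]$, we get
\begin{equation}\label{LY1}
\Lip(P_TF)\le C\|F\|_\infty+C\e^{-\delta T}\|D^LF\|_\infty .
\end{equation}

Now let $F$ be bounded and Lipschitz. Let $(x_i)$ be the grid of mesh $1/n$ in $[-n,n]^d$. Take its multilinear nodal functions, compose them with the projection onto the cube, and mollify at scale $1/n$. This gives a smooth partition of unity $(\psi_i)$ such that $\Lip(\sum_if(x_i)\psi_i)\le\sqrt d\,\Lip(f)$ and $\sum_i\mu(\psi_i)\delta_{x_i}\to\mu$ in $\PP_1$.

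Extend $p\mapsto F(\sum_ip_i\delta_{x_i})$ from the simplex to its affine hull, keeping its supremum norm and its Lipschitz constant for $\|\cdot\|_*$. Mollify the extension at scale $1/n$ in this norm, and evaluate it at $p_i=\mu(\psi_i)$. We obtain $F_n\in C_b^1(\PP_1)$ with
$$\|F_n\|_\infty\le\|F\|_\infty,\qquad\|D^LF_n\|_\infty\le\sqrt d\,\Lip(F),\qquad F_n\to F\ \text{pointwise}.$$
Then \eqref{LY} follows from \eqref{LY1} by dominated convergence.
\end{proof}

\section{Exponential ergodicity}

\subsection{The measure-valued process}

\begin{thm}\label{T4}
Assume {\bf (A)} and {\bf (H)}. For all $\si,\si_0>0$, the semigroup $P_t$ has a unique invariant probability measure $\Pi$ on $\PP_1$. There are $C,\lambda>0$ such that every Lipschitz function $F$ on $\PP_1$ satisfies
\begin{align}
\Lip(P_tF)&\le C\e^{-\lambda t}\Lip(F),\qquad t\ge0,\label{con}\\
\sup_{\mu\in\PP_1}|P_tF(\mu)-\Pi(F)|&\le C\e^{-\lambda t}\Lip(F),\qquad t\ge1.\label{erg}
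\end{align}
In particular, this holds in all the cases of Theorem $\ref{T2}$.
\end{thm}

Estimate \eqref{LY} deals with nearby initial laws. For distant ones, we let the common noise push all the mass to a region where the confinement is very steep.

\begin{lem}\label{L7}
Assume {\bf (A)}. For every $\vv>0$, with positive probability,
$$\sup_{\mu,\mu'\in\PP_1}\W_1\big(S_1(\mu,\si_0W),S_1(\mu',\si_0W)\big)\le\vv .$$
\end{lem}

\begin{proof}
Fix $z\in\R^d$ with $|z|>1$. Consider the paths $w_t=-tb(z)+e_t$ such that $|e_t|<1$ and $|b(z+e_t)-b(z)|<1$ on $[0,1]$. They form a nonempty open set, to which $\si_0W$ belongs with positive probability. For such a path, $Z_t=Y_t+w_t-z-e_t$ solves
$$\d Z_t=\{b(Z_t+z+e_t)-b(z)+(K*\L(Z_t))(Z_t)\}\d t+\si\,\d B_t .$$
Let $\mu$ have compact support, and put $m(t)=\E|Z_t|^2$. It\^o's formula and \eqref{dis} with $y=z+e_t$ give
$$m'\le C-\Lambda m-2\theta_1m^{1+\gamma/2},\qquad\Lambda:=2\theta_1(|z|-1)^\gamma-C,$$
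where $C$ does not depend on $z$ or $\mu$. When $\Lambda>0$, it follows that $m(1/2)\le C'$ with $C'$ independent of $z$ and $\mu$. Then $m(1)\le C'\e^{-\Lambda/2}+C/\Lambda$. For large $|z|$ we obtain $\W_1(S_1(\mu,w),\delta_{z+e_1})\le\vv/2$. By Lemma \ref{L1}(1), this extends to all $\mu\in\PP_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $C_1$ be the constant in \eqref{LY} for $\delta=1$, and fix $T\ge2$ with $C_1\e^{-T}\le\frac14$. Consider the complete metric $\varrho:=1\wedge(4C_1\W_1)$, and let $[F]$ denote the Lipschitz constant for $\varrho$.

Suppose that $[F]\le1$. After adding a constant, $0\le F\le1$ and $\Lip(F)\le4C_1$. By \eqref{LY}, $\Lip(P_TF)\le2C_1$. Hence
$$|P_TF(\mu)-P_TF(\mu')|\le\tfrac12\varrho(\mu,\mu')\quad\text{if }\varrho(\mu,\mu')<1 .$$
If $\varrho(\mu,\mu')=1$, we drive both solutions by the same $W$, and apply Lemma \ref{L7} on $[T-1,T]$ with $\vv=1/(8C_1)$. If $p>0$ is the probability in that lemma, then
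$$|P_TF(\mu)-P_TF(\mu')|\le\E\varrho(\mu_T,\mu'_T)\le1-p/2 .$$
We have shown that $[P_TF]\le(1-p/2)[F]$.

By Kantorovich duality, $P_T^*$ is a strict contraction of the probability measures on $\PP_1$, for the Wasserstein distance built on $\varrho$. So it has a unique fixed point $\Pi$. Each $P_t^*\Pi$ is also a fixed point, so $\Pi$ is the unique invariant measure of the semigroup.

Let now $F$ be Lipschitz, with $F(\delta_0)=0$. By \eqref{mom} and Lemma \ref{L1}(1), $F$ is $\Pi$-integrable and $\|P_1F\|_\infty+\Lip(P_1F)\le C\Lip(F)$. Therefore
$$[P_{1+nT}F]\le C(1-p/2)^n\Lip(F).$$
The seminorm $[\cdot]$ controls both the oscillation and $\Lip$. For $s\le T$, the operator $P_s$ does not increase the oscillation, and it increases $\Lip$ by a factor of at most $\e^{cT}$. Since $\Pi(P_tF)=\Pi(F)$, we obtain \eqref{con} and \eqref{erg}.
\end{proof}

\begin{rem}
The measure $\Pi$ is genuinely infinite-dimensional. Let $f_1,\dots,f_n\in C^1(\R^d)$ be Lipschitz and linearly independent modulo constants. By Lemma \ref{L3}, the variables $\mu_1(f_i)$ have bounded Malliavin derivatives. By Theorem \ref{T1}, these derivatives are a.s. linearly independent. The Bouleau--Hirsch criterion \cite[Theorem 2.1.2]{N} shows that $(\mu_1(f_i))_{i\le n}$ has a density, for every initial law. By invariance, $(\mu(f_i))_{i\le n}$ has a density under $\Pi$.
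\end{rem}

\begin{rem}
With a harmonic confinement, the common noise does not remove phase transitions. Let $b(x)=-x$ and let $K$ be odd. The mean of $\mu_t$ is then an Ornstein--Uhlenbeck process, while the centered law solves the equation with $\si_0=0$. Each stationary law $\nu$ of that equation gives its own invariant measure, namely the law of $\tau_Z\nu$ with $Z\sim N(0,\frac{\si_0^2}2I)$.
\end{rem}

\subsection{The particle system}

Let $B^1,\dots,B^N,W$ be independent Brownian motions, and consider
$$\d X^i_t=\{b(X^i_t)+(K*\mu^N_t)(X^i_t)\}\d t+\si\,\d B^i_t+\si_0\,\d W_t,\qquad\mu^N_t:=\frac1N\sum_{i=1}^N\delta_{X^i_t},$$
with deterministic initial positions. Let $\vv_N=N^{-1/2}$ if $d=1$, $\vv_N=N^{-1/2}\log(1+N)$ if $d=2$, and $\vv_N=N^{-1/d}$ if $d\ge3$.

\begin{thm}\label{T5}
Assume {\bf (A)} and {\bf (H)}. There are $C,\lambda>0$ such that for all $N$, all initial positions and all $F$ with $\Lip(F)\le1$,
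\begin{align}
\sup_{t\ge0}|\E F(\mu^N_t)-P_tF(\mu_0^N)|&\le C\vv_N\big(1+\mu_0^N(|\cdot|^4)\big)^{1/4},\label{poc}\\
|\E F(\mu_t^N)-\Pi(F)|&\le C(\e^{-\lambda t}+\vv_N),\qquad t\ge2.\label{poc2}
\end{align}
\end{thm}

\begin{proof}
The proof of \eqref{mom} applies to $\mu^N_t$, with constants independent of $N$. Let $\mu_t=S_t(\mu_0^N,\si_0W)$. Let $\bar X^i$ solve the $i$th equation with $\mu_t$ in place of $\mu^N_t$, starting from $X^i_0$, and let $\bar\mu_t^N$ be the empirical measure of the $\bar X^i_t$. Given $W$, these points are independent, and the average of their laws is $\mu_t$. So for every Borel set $A$,
$$\E\big(|\bar\mu^N_t(A)-\mu_t(A)|\,\big|\,W\big)\le\min\big\{2\mu_t(A),\sqrt{\mu_t(A)/N}\big\}.$$
This inequality is the only property of the sample used in the proof of \cite[Theorem 1]{FG}. With $p=1$ and $q=4$, that proof gives
$$\E\big(\W_1(\bar\mu^N_t,\mu_t)\,\big|\,W\big)\le C\vv_N\,\mu_t(|\cdot|^4)^{1/4}.$$
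Apply \eqref{diff} to $X^i-\bar X^i$ and average over $i$. For $t\le1$, Gronwall's lemma yields
$$\W_1(\mu_t^N,\bar\mu_t^N)\le C\int_0^t\W_1(\bar\mu^N_s,\mu_s)\,\d s .$$
Together with \eqref{mom}, this gives
\begin{equation}\label{one}
\sup_{t\le1}\E\,\W_1(\mu^N_t,\mu_t)\le C\vv_N\big(1+\mu_0^N(|\cdot|^4)\big)^{1/4}.
\end{equation}

Put $t_k=k\wedge t$ and $F_k=P_{t-t_{k+1}}F$. Then
$$\E F(\mu^N_t)-P_tF(\mu_0^N)=\sum_{0\le k<t}\E\big[F_k(\mu^N_{t_{k+1}})-P_{t_{k+1}-t_k}F_k(\mu^N_{t_k})\big].$$
We use \eqref{one} from time $t_k$, the moment bound for $\mu^N_{t_k}$, and \eqref{con}. They show that the $k$th term is at most $C\e^{-\lambda(t-t_{k+1})}$ times the right side of \eqref{one}. Summing proves \eqref{poc}. Finally, apply \eqref{poc} from time $1$, at which $\E\mu_1^N(|\cdot|^4)\le C$ for all initial positions. Combining this with \eqref{erg} gives \eqref{poc2}.
\end{proof}

\end{document}
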